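\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\pe}[1]{\langle#1\rangle}
\newcommand{\ran}{\operatorname{ran}}

\begin{document}

\title[Conditional bases and a problem of Pearcy]{Rank-one perturbations of diagonal operators:\\ Conditional bases and a problem of Pearcy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pearcy asked whether rank-one perturbations of diagonal normal operators have non trivial closed invariant subspaces. Guo, Jiang, Wang and Zhu have recently shown that they do. We prove that the answer becomes negative under an arbitrarily weak relaxation of the hypothesis on the basis. There is a bounded operator $D$ on a complex Hilbert space, diagonal with respect to a Schauder basis $\{e_k\}$, which has a rank-one perturbation without non trivial closed invariant subspaces. The basis can be chosen so that
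$$\sum_{k\geq 1}\|e_k-o_k\|^p<\infty\qquad\text{for every } p>2,$$
where $\{o_k\}$ is an orthonormal basis, and so that its conditionality constants tend to infinity as slowly as desired. Both statements are optimal.
\end{abstract}

\maketitle

\section{Introduction and preliminaries}

A diagonal operator has an abundance of invariant subspaces, and it is natural to ask whether a perturbation of rank one can leave it with none. Pearcy \cite[Problem K]{Pearcy} posed this question for operators
$$T=D+u\otimes v,\qquad (u\otimes v)x=\pe{x,v}u,$$
where $D$ is diagonal with respect to an orthonormal basis $\{e_k\}$ of a complex Hilbert space and its eigenvalues are dense in the unit disc $\D$.

For a long time, progress was measured by the summability required of the coefficients $\{\alpha_k\}$ of $u$ and $\{\beta_k\}$ of $v$. Foia\c{s}, Jung, Ko and Pearcy \cite{FJKP} treated coefficients in $\ell^{2/3}$, and Fang and Xia \cite{FX} coefficients in $\ell^1$. Gallardo-Guti\'errez and Gonz\'alez-Do\~na showed first that one of the two sequences being in $\ell^1$ is enough \cite{GG1}. They then came within a logarithm of the general case.

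\begin{thm}[Gallardo-Guti\'errez and Gonz\'alez-Do\~na, \cite{GG2}]
Let $\{e_k\}$ be orthonormal and suppose that $\alpha_k\beta_k\neq0$ for all $k$. If
$$\sum_{k\geq1}|\alpha_k|^2\log\frac1{|\alpha_k|}+|\beta_k|^2\log\frac1{|\beta_k|}<\infty,$$
then $D+u\otimes v$ has a non trivial closed hyperinvariant subspace.
\end{thm}

The existence of invariant subspaces has now been established with no condition on the coefficients.

\begin{thm}[Guo, Jiang, Wang and Zhu, {\cite[Theorem 1.1]{GJWZ}}]
On a separable, infinite dimensional complex Hilbert space, every trace class perturbation of a subnormal operator has a non trivial closed invariant subspace.
\end{thm}

On the other hand, Hilbert space operators without non trivial closed invariant subspaces do exist. They were obtained in \cite{Cl} by the \emph{coupled-block construction} (see also \cite{Ba} and \cite{Tao}). One would therefore like to know where the positive theory ends.

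For rank-one perturbations of diagonal operators, the only hypothesis left is the one on the basis. By similarity, the theorem of Guo, Jiang, Wang and Zhu covers all Riesz bases. In particular, by a classical theorem of Bari, it covers every basis with $\sum_k\|e_k-o_k\|^2<\infty$ for some orthonormal basis $\{o_k\}$. Our main result says that the square cannot be replaced here by any function of smaller order.

\begin{thm}[see Theorem \ref{main}]
Let $\psi:[0,\infty)\to[0,\infty)$ be continuous and nondecreasing, with $\psi(t)=o(t^2)$ as $t\to0$. There are a Schauder basis $\{e_k\}$ and an orthonormal basis $\{o_k\}$ of $\ell^2$ with
$$\sum_{k\geq1}\psi(\|e_k-o_k\|)<\infty,$$
a bounded operator $D$ which is diagonal with respect to $\{e_k\}$, and vectors $u,v$ such that $D+u\otimes v$ has no non trivial closed invariant subspace.
\end{thm}

The basis is also a Bessel sequence, its basis constant is as close to $1$ as we wish, and its conditionality constants grow as slowly as we wish. The closure of the set of eigenvalues of $D$ contains $\overline{\D}$, and the perturbation has arbitrarily small norm.

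The operator is a limit of matrices, and two tasks alternate in its construction. The first is to remove invariant subspaces. Here we use the coupled-block step of \cite{Cl}, in the form given by Badea \cite[Lemma 2.4 and Proposition 3.2]{Ba}. Lemma \ref{coupling} below is this known step, and we include its short proof. It produces matrices whose eigenvectors, after the rank-one perturbation, are under no control at all.

The second task is to repair these eigenvectors. In Lemma \ref{dilution} we show that every matrix with simple spectrum is an orthogonal summand of a matrix having an almost orthonormal basis of eigenvectors, with no increase in the norm of any polynomial. This lemma combines Pe\l czy\'nski's device of splitting a projection into many small pieces \cite{Pe} with a matrix version of the weighted Haar systems of Olevskii \cite{Ol}.

The repair creates isolated eigenvalues, and these have to be removed without undoing either task. We do this in Proposition \ref{absorb}, by an elementary nilpotent approximation in the tradition of \cite{He} and by Baranovsky's theorem on commuting nilpotent matrices \cite{Bar}.

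Two limitations should be stated. The operator $D$ is not normal, so this paper does not decide whether Hilbert--Schmidt perturbations of normal operators have invariant subspaces. Also, the eigenvalues of $D$ lie in $(1+\varepsilon)\overline\D$, and we do not know whether they can all be placed in $\D$.

Section \ref{sec2} contains the proof of the main theorem. In Section \ref{sec3} we show that it is sharp and describe the coefficients of $u$ and $v$. The rest of this section fixes notation and collects some tools.

\subsection{The framework}
All Hilbert spaces are complex. The symbol $\oplus$ denotes an orthogonal sum, and $P_H$ is the orthogonal projection onto a subspace $H$. A matrix has \emph{simple spectrum} if its characteristic polynomial has no multiple root. We shall use the following two facts about matrices.

\begin{thm}[Baranovsky, \cite{Bar}]
The variety of pairs of commuting nilpotent complex $n\times n$ matrices is irreducible.
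\end{thm}

The pairs whose first member is cyclic form a non-empty Zariski open subset of this variety. Hence they are dense in it for the norm topology.

\begin{lemma}\label{poles}
Let $T$ be a cyclic operator on a finite dimensional Hilbert space $H$. For a dense set of pairs $(u,v)\in H\times H$, the operator $T-u\otimes v$ has simple spectrum disjoint from $\sigma(T)$.
\end{lemma}

\begin{proof}
Cyclic vectors are dense. If $u$ is cyclic, the map
$$v\mapsto\det(z-T+u\otimes v)=\det(z-T)\big(1+\pe{(z-T)^{-1}u,v}\big)$$
is injective and real affine. It is therefore a homeomorphism onto the monic polynomials of degree $\dim H$. Among these, the polynomials with simple roots outside $\sigma(T)$ are dense.
\end{proof}

\subsection{Blocks and extensions}
In this subsection all spaces are finite dimensional. A \emph{block} is a cyclic nilpotent operator. A \emph{mixed block} is a cyclic operator which has $0$ as an eigenvalue and whose non zero eigenvalues have algebraic multiplicity one. Every block is a mixed block.

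For a mixed block $T$, let $T^\circ$ be the product of $T$ with its Riesz projection at $0$. Thus $T^\circ=T$ when $T$ is a block. We put
$$\NN(T)=\{p(T^\circ):p\in z^2\C[z]\},\qquad \NN_1(T)=\{A\in\NN(T):\|A\|\le1\}.$$
As in \cite{Ba} and \cite{Tao}, we measure how well $x$ reaches $y$ by
$$r_T(x,y)=\max\{|\pe{Ax,y}|:A\in\NN_1(T)\}.$$
For $\mu>0$ we also consider the regularization
$$\Phi_T^\mu(a,b)=\inf_{x,y}\Big(r_T(x,y)+\mu\|x-a\|^2+\mu\|y-b\|^2\Big).$$

\begin{definition}
Let $T$ and $T'$ be mixed blocks on $H$ and $H'$, where $H\subset H'$. We call $T'$ a \emph{$\delta$-extension} of $T$ if
\begin{enumerate}
\item[(E1)] $\|T'-T\oplus N\|\le\delta$ for some operator $N$ on $H'\ominus H$;
\item[(E2)] $\Phi^\mu_{T'}(a,b)\ge\Phi^\mu_T(a,b)-\delta$ for all $\mu>0$ and all $a,b$ in the closed unit ball of $H$.
\end{enumerate}
\end{definition}

A $\delta'$-extension of a $\delta$-extension is a $(\delta+\delta')$-extension. Condition (E2) will always be checked by means of the next lemma, which replaces the Chebyshev argument in \cite[Lemma 2.3]{Ba}.

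\begin{lemma}\label{criterion}
Let $T,T'$ be mixed blocks on $H\subset H'$. Let $V_-,V_+:H'\to H$ be linear maps which are the identity on $H$ and satisfy
$$\|V_-x\|^2+\|V_+x\|^2\le2\|x\|^2\qquad(x\in H').$$
Suppose that for all $A_-,A_+\in\NN_1(T)$ the operator
$$\widetilde A=\tfrac12(V_-^*A_-V_-+V_+^*A_+V_+)$$
lies within distance $\gamma$ of $\NN(T')$. Then {\rm(E2)} holds with $\delta=8\gamma$.

In particular, this is so if $A\oplus0$ lies within distance $\gamma$ of $\NN(T')$ for every $A\in\NN_1(T)$.
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality $\|\widetilde A\|\le1$, so $\widetilde A$ lies within $2\gamma$ of $\NN_1(T')$. Optimizing $A_-$ and $A_+$ separately, we get
$$r_{T'}(x,y)\ge\frac12\sum_\pm r_T(V_\pm x,V_\pm y)-2\gamma\|x\|\|y\|.$$
Let $a,b$ be in the unit ball of $H$. The choice $x=0$, $y=b$ gives $\Phi^\mu_{T'}(a,b)\le\mu$, so in the infimum we may assume $\|x\|,\|y\|\le2$. Since $V_\pm x-a=V_\pm(x-a)$, and likewise for $y$, the expression to be minimized is at least
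$$\frac12\sum_\pm\Big(r_T(V_\pm x,V_\pm y)+\mu\|V_\pm x-a\|^2+\mu\|V_\pm y-b\|^2\Big)-8\gamma\ \ge\ \Phi_T^\mu(a,b)-8\gamma.$$
For the last assertion take $V_-=V_+=P_H$.
\end{proof}

\section{Rank-one perturbations of diagonal operators without invariant subspaces}\label{sec2}

Throughout this section we fix:
\begin{itemize}
\item a number $0<\varepsilon<1$;
\item a continuous nondecreasing function $\psi:[0,\infty)\to[0,\infty)$ with $\psi(t)=o(t^2)$ as $t\to0$;
\item an unbounded sequence $1\le L_1\le L_2\le\cdots$.
\end{itemize}
The full form of our result is the following.

\begin{theorem}\label{main}
On a separable, infinite dimensional Hilbert space there exist a Schauder basis $\{e_k\}_{k\ge1}$, a bounded operator $D$ with $De_k=\lambda_ke_k$ for all $k$, and vectors $u,v$ of norm at most $\varepsilon$, such that
$$T=D+u\otimes v$$
has no non trivial closed invariant subspace. Moreover:
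\begin{enumerate}
\item[(i)] there is an orthonormal basis $\{o_k\}_{k\ge1}$ with $\sum_k\psi(\|e_k-o_k\|)\le\varepsilon$;
\item[(ii)] the basis constant of $\{e_k\}$ is at most $1+\varepsilon$;
\item[(iii)] for every $x=\sum_kc_ke_k$ and every finite non-empty set $I$ of indices,
$$\frac1{(1+\varepsilon)L_{|I|}}\Big(\sum_{k\in I}|c_k|^2\Big)^{1/2}\le\|x\|\le(1+\varepsilon)\Big(\sum_{k\ge1}|c_k|^2\Big)^{1/2};$$
\item[(iv)] $\overline\D\subset\overline{\{\lambda_k:k\ge1\}}\subset(1+\varepsilon)\overline\D$.
\end{enumerate}
\end{theorem}

Until the final passage to the limit, all spaces are finite dimensional.

\subsection{Removing invariant subspaces}
We begin with the coupled-block step of \cite{Cl} and \cite{Ba}.

\begin{lemma}\label{coupling}
Let $t$ be a block on a space $K$ of dimension $d\ge2$, and let $\delta>0$. There are $\ell\ge3$, a block $S$ on $K^\ell$ and $\mu>0$ with the following properties, where $a\in K$ is identified with $(a,0,\dots,0,a)/\sqrt2$:
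\begin{enumerate}
\item[(a)] $\|S-t\oplus\dots\oplus t\|\le\delta$, and $S$ is a $\delta$-extension of $t$;
\item[(b)] $\Phi_S^\mu(a,b)\ge\mu/8$ for all unit vectors $a,b\in K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau>0$ be small. The Taylor polynomial $P_m$ of $(1-z^2)^{-1/m}$ of degree less than $d$ tends to $1$ as $m\to\infty$. For large $m$ it is therefore a product of factors $1-wz$ with $|w|\le\tau$. Factoring $(1-z^2)P_m^m$, and adding factors with $w=0$ if necessary, we find $\ell\ge2d+1$ and numbers $w_1,\dots,w_\ell$ such that
$$w_1=-1,\quad w_\ell=1,\quad |w_j|\le\tau\ \ (1<j<\ell),\quad \prod_{j=1}^\ell(1-w_jz)\equiv1\pmod{z^d}.$$

On $K^\ell$ let $X=t\oplus\dots\oplus t$ and $(Yx)_j=w_jtx_j+\tau x_{j-1}$, where $x_0=0$. Then $X$ and $Y$ commute. As a matrix over $\C[t]$, the operator $Y$ has characteristic polynomial $\prod_j(\lambda-w_jt)=\lambda^\ell$, so $Y^\ell=0$.

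Let $g=(g_1,0,\dots,0)$, where $g_1$ is cyclic for $t$. Since $Y$ is bidiagonal, the vectors $g_{ij}=X^iY^jg$, $0\le i<d$, $0\le j<\ell$, form a basis. Define $Rg_{d-1,j}=Y^{j+1}g$, and $Rg_{ij}=0$ for $i<d-1$. Put $S=X+cR$, with $c>0$ so small that $\|cR\|\le\tau$. Then $S$ is a block with cyclic vector $g$, and $S^d=cY$. In particular $Y\in\NN(S)$.

(a) The subspace $K$ reduces $X$, so (E1) holds if $\tau\le\delta$. Put $Z=(-t)\oplus0\oplus\dots\oplus0\oplus t$. Then $\|Y-Z\|\le\tau(1+\|t\|)$, and for $k\ge2$
\begin{align*}
\tfrac12(XZ^{k-1}+Z^k)&=0\oplus\dots\oplus0\oplus t^k,\\
\tfrac12(-1)^{k-1}(XZ^{k-1}-Z^k)&=t^k\oplus0\oplus\dots\oplus0.
\end{align*}
Replacing $X,Z$ by $S,Y$ on the left produces elements of $\NN(S)$. The error is $O(\tau)$, with a constant depending only on $t$ and $k$. As $\NN(t)$ is finite dimensional, Lemma \ref{criterion} applies with $V_-x=\sqrt2x_1$, $V_+x=\sqrt2x_\ell$ and $\gamma=O(\tau)$. This gives (E2) for small $\tau$.

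(b) Every vector in $\ran Y^d=\ran S^{d^2}$ has first coordinate $0$. So if $x_1\ne0$, then $x\notin\ran S^{d^2}$, and since $S$ is a block,
$$\NN(S)x\supset\ran S^{d^2+1}\supset\ran S^{d\ell-d^2}=\ker S^{d^2}=\ker Y^d.$$
The last space contains all vectors $(0,\dots,0,h)$. Hence $r_S(x,y)>0$ whenever $x_1\ne0$ and $y_\ell\ne0$. Let $\mu>0$ be the minimum of the continuous function $r_S$ on the compact set
$$\{(x,y):\ \|x\|,\|y\|\le2,\ \ \|x_1\|,\|y_\ell\|\ge1/\sqrt8\}.$$
If $a,b\in K$ are unit vectors and $\|x-a\|^2+\|y-b\|^2\le1/8$, then $(x,y)$ belongs to this set. Statement (b) follows.
\end{proof}

We need the same conclusion for mixed blocks. It is essential that the resolvents remain bounded off a prescribed connected set, since this is what will protect the eigenvectors of $D$ already constructed.

\begin{proposition}\label{absorb}
Let $T$ be a mixed block on $H$, with $\dim H\ge2$. Let $\Omega$ be a bounded connected open set containing $\sigma(T)$. Then there are blocks $S_j$ on spaces $K_j\supsetneq H$, and numbers $\mu_j>0$, such that:
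\begin{enumerate}
\item[(a)] $S_j$ is a $\delta_j$-extension of $T$, where $\delta_j\to0$;
\item[(b)] $\Phi_{S_j}^{\mu_j}(a,b)\ge\mu_j/8$ for all unit vectors $a,b\in H$;
\item[(c)] $\limsup_j\|p(S_j)\|\le\max\{\|p(T)\|,\sup_\Omega|p|\}$ for every polynomial $p$;
\item[(d)] $\sup_j\sup_{\lambda\notin\Omega}\|(S_j-\lambda)^{-1}\|<\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $H^\circ$ be the Riesz subspace of $T$ at $0$. Let $b_1,\dots,b_r$ be the non zero eigenvalues, with eigenvectors $x_1,\dots,x_r$.

For each $i$ there is a function $f_i$, holomorphic near $\overline\D$, with
$$f_i(0)=0,\qquad f_i(1)=b_i,\qquad f_i(\overline\D)\subset\Omega.$$
Indeed, join $0$ to $b_i$ by a polynomial path $\gamma:[0,1]\to\Omega$. Take an open rectangle containing $[0,1]$ which $\gamma$ maps into $\Omega$, and a Riemann map $\varphi$ of $\D$ onto it with $\varphi(0)=0$. Then $f_i(z)=\gamma(\varphi(\rho z))$, with $\rho=\varphi^{-1}(1)$, has these properties.

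Let $J_j$ be the nilpotent Jordan cell on $\C^j$ and let $\xi_j=j^{-1/2}(1,\dots,1)$. We have $\|J_j\xi_j-\xi_j\|=\|J_j^*\xi_j-\xi_j\|=j^{-1/2}$. Hence, if $h$ is holomorphic near $\overline\D$ and $h(J_j)'$ denotes the compression of $h(J_j)$ to $\xi_j^\perp$, then
\begin{equation}\label{jordan}
\|h(J_j)-h(1)\oplus h(J_j)'\|\to0,\qquad \|h(J_j)'\|\le\|h(J_j)\|\le\sup_{\D}|h|.
\end{equation}
The last estimate is von Neumann's inequality.

Put $H_j=H\oplus(\xi_j^\perp)^r$, and define an isomorphism $\Psi_j:H^\circ\oplus(\C^j)^r\to H_j$ by
$$\Psi_j\big(x,(c_i\xi_j+y_i)_i\big)=\Big(x+\sum_ic_ix_i,\ (y_i)_i\Big)\qquad(y_i\perp\xi_j).$$
The norms of $\Psi_j$ and $\Psi_j^{-1}$ are bounded independently of $j$. The operator
$$T_j=\Psi_j\big(T|_{H^\circ}\oplus f_1(J_j)\oplus\dots\oplus f_r(J_j)\big)\Psi_j^{-1}$$
is nilpotent. By \eqref{jordan}, for every polynomial $p$,
$$\Big\|p(T_j)-p(T)\oplus\bigoplus_i(p\circ f_i)(J_j)'\Big\|\to0.$$
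So the $T_j$ satisfy (c), and they satisfy (E1) with errors tending to $0$. They also satisfy (d), by von Neumann's inequality for the functions $1/(f_i-\lambda)$.

The nilpotent operator $T^\circ\oplus0$ commutes with $T_j$. By Baranovsky's theorem there is a commuting nilpotent pair $(t_j,y_j)$, with $t_j$ cyclic, as close as we like to $(T_j,T^\circ\oplus0)$. Then $y_j$ is a polynomial in $t_j$ without constant term. Consequently $p(y_j)\in\NN(t_j)$ for every $p\in z^2\C[z]$.

The elements of $\NN_1(T)$ can be written as $p(T^\circ)$ with $p\in z^2\C[z]$ of bounded degree and with bounded coefficients. So $p(y_j)$ approximates $p(T^\circ)\oplus0$ uniformly over $\NN_1(T)$. If the pairs are chosen close enough, Lemma \ref{criterion} shows that the blocks $t_j$ satisfy (a), and they inherit (c) and (d).

Finally, apply Lemma \ref{coupling} to each $t_j$, with a tolerance small enough to preserve (a), (c) and (d). The resulting blocks $S_j$ also satisfy (b).
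\end{proof}

\subsection{Repairing the eigenvectors}
Let $\mathbf e=(e_1,\dots,e_N)$ be an ordered basis of a finite dimensional space. We denote by $\kappa(\mathbf e)$ the least constant $\kappa$ such that
$$\Big\|\sum_{k\le m}c_ke_k\Big\|\le\kappa\|x\|,\qquad \|x\|\le\kappa\Big(\sum_k|c_k|^2\Big)^{1/2},\qquad \Big(\sum_{k\in I}|c_k|^2\Big)^{1/2}\le\kappa L_{|I|}\|x\|$$
for all $x=\sum_kc_ke_k$, all $m\le N$ and all non-empty $I$. If $\mathbf o=(o_1,\dots,o_N)$ is an orthonormal basis, we put
$$\theta(\mathbf e,\mathbf o)=\sum_k\psi(\|e_k-o_k\|).$$

Both quantities depend continuously on the bases, and $\kappa=1$ for an orthonormal basis. If bases of two orthogonal spaces are written one after the other, the constant $\kappa$ of the result is the larger of their two constants; here we use that $\{L_m\}$ is nondecreasing. An isomorphism $\Theta$ with $\|\Theta\|,\|\Theta^{-1}\|\le c$ increases $\kappa$ by a factor of at most $c^2$.

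\begin{lemma}\label{dilution}
Let $A$ be an operator with simple spectrum on $E$, and let $\delta>0$. There are an operator $B$ on a space $F$, a basis $\mathbf f$ of $E\oplus F$ consisting of eigenvectors of $A\oplus B$, an orthonormal basis $\mathbf o$ of $E\oplus F$, and an operator $V$ on $E\oplus F$, such that:
\begin{enumerate}
\item[(a)] $\sigma(B)=\sigma(A)$, and $\|p(B)\|\le\|p(A)\|$ for every polynomial $p$;
\item[(b)] $\kappa(\mathbf f)\le1+\delta$ and $\theta(\mathbf f,\mathbf o)\le\delta$;
\item[(c)] $V$ is diagonal with respect to $\mathbf f$, it has simple spectrum on each eigenspace of $A\oplus B$, and $VE\subset F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d=\dim E$. Take a basis of eigenvectors of $A$, scaled so that its Gram matrix $G$ satisfies $0<G\le I$. Then $A$ is unitarily equivalent to $G^{1/2}\Lambda G^{-1/2}$ on $\C^d$, where $\Lambda$ is diagonal. Put $C=\|G^{-1/2}\|\ge1$. We shall choose a large integer $m$, and afterwards a much larger integer $n$.

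On $\C^{2^n}$ let $\Ex_j$, $0\le j\le n$, be the orthogonal projection which averages over each of the $2^j$ dyadic intervals of length $2^{n-j}$. Put $\Delta_0=\Ex_0$ and $\Delta_j=\Ex_j-\Ex_{j-1}$ for $j\ge1$. On $\C^{2^n}\otimes\C^d$ define
$$W=\sum_{j=0}^n\Delta_j\otimes G^{s_j/2},\qquad s_j=\max\{0,1-j/m\}.$$
Then $C^{-1}I\le W\le I$, and $W$ is the identity on the kernel of $\Ex:=\Ex_m\otimes I$.

Let $\mathbf o=(o_{k,i})$ be the standard basis of $\C^{2^n}\otimes\C^d$, ordered lexicographically, and let $f_{k,i}=Wo_{k,i}$. These vectors are eigenvectors of
$$W(I\otimes\Lambda)W^{-1}=\sum_{j=0}^n\Delta_j\otimes G^{s_j/2}\Lambda G^{-s_j/2}.$$
We identify the summand with $j=0$ with $A$ on $E$, and we let $B$ on $F$ be the sum of the others.

(a) The spectra agree. For $0\le s\le1$, the three lines theorem gives
$$\|G^{s/2}p(\Lambda)G^{-s/2}\|\le\|p(\Lambda)\|^{1-s}\|p(A)\|^s\le\|p(A)\|.$$

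(c) Let $M$ be a diagonal matrix on $\C^{2^n}$ with distinct entries whose sum is $0$. Put $V=W(M\otimes I)W^{-1}$. Since $\Delta_0M\Delta_0=0$, we have $VE\subset F$. The other assertions are clear.

(b) Let $Q_I$ be the orthogonal projection onto the span of a set $I$ of standard basis vectors. Since $\|\Ex o_{k,i}\|=2^{(m-n)/2}$, the Hilbert--Schmidt norm gives
\begin{equation}\label{small}
\|Q_I\Ex\|=\|\Ex Q_I\|\le|I|^{1/2}2^{(m-n)/2}.
\end{equation}

We first estimate the partial sum projections. Let $\chi$ be multiplication on $\C^{2^n}$ by the indicator function of an initial segment, and let $j<l$. There is at most one dyadic interval $J$ of length $2^{n-l+1}$ on which $\chi$ is not constant. On every other such interval, the functions in the range of $\chi\Delta_l$ have mean zero. Hence $\Delta_j\chi\Delta_l=\Delta_j\mathbf 1_J\chi\Delta_l$, and
$$\|\Delta_l\chi\Delta_j\|=\|\Delta_j\chi\Delta_l\|\le\|\Ex_j\mathbf 1_J\|\le2^{-(l-j-1)/2}.$$
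Now
$$W(\chi\otimes I)W^{-1}-\chi\otimes I=\sum_{j\ne l}\Delta_j\chi\Delta_l\otimes\big(G^{(s_j-s_l)/2}-I\big),$$
and $\|G^{(s_j-s_l)/2}-I\|\le C^{|j-l|/m}-1$. Summing along the diagonals $|j-l|=h$, we see that this operator has norm at most
$$2\sum_{h\ge1}2^{-(h-1)/2}\big(C^{h/m}-1\big).$$
This bound does not depend on $n$ or $\chi$, and it tends to $0$ as $m\to\infty$. Fix $m$ so that it is at most $\delta/2$.

A partial sum projection of $\mathbf f$ has the form $WPW^{-1}$, where $P=\chi\otimes I+Q_I$ is an orthogonal projection and $|I|\le d$. By \eqref{small},
$$\|WQ_IW^{-1}-Q_I\|\le\|(W-I)Q_IW^{-1}\|+\|Q_I(W^{-1}-I)\|\le2Cd^{1/2}2^{(m-n)/2}.$$
Thus $\|WPW^{-1}\|\le1+\delta$ for large $n$.

The second inequality in the definition of $\kappa$ holds because $\|W\|\le1$. For the third we have to bound $\|Q_IW^{-1}\|$. Choose $m_0$ with $L_{m_0}\ge C$. If $|I|\ge m_0$, then $\|Q_IW^{-1}\|\le C\le L_{|I|}$. If $|I|<m_0$, then \eqref{small} gives
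$$\|Q_IW^{-1}\|\le1+Cm_0^{1/2}2^{(m-n)/2}\le1+\delta$$
for large $n$.

Finally, $\|f_{k,i}-o_{k,i}\|\le2^{(m-n)/2}$, so
$$\theta(\mathbf f,\mathbf o)\le d\,2^n\psi\big(2^{(m-n)/2}\big).$$
The right hand side tends to $0$ as $n\to\infty$, because $\psi(t)=o(t^2)$.
\end{proof}

\subsection{The inductive step}
The polynomials which detect cyclic vectors must stay bounded on all summands added later. For this reason we place the eigenvalue $0$ on the boundary of the disc, and work with
$$\B=\{z:|z+1|\le1\},\qquad \B_\varepsilon=\{z:|z+1|<1+\varepsilon\}.$$
Below, \emph{star-shaped} means star-shaped with respect to $-1$.

\begin{lemma}\label{peak}
Let $\Sigma$ be the union of $\B$ and finitely many segments $[-1,\lambda]$. Let $q$ be a polynomial with $q(0)=0$, let $d\ge1$ and let $\eta>0$. There is a polynomial $p$ with $p\equiv q\pmod{z^d}$ and $\sup_\Sigma|p|\le\eta$.
\end{lemma}

\begin{proof}
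Near $0$, the set $\Sigma$ is contained in $\{\operatorname{Re}z\le0\}\cup\R$. So for small $s>0$ the function
$$h_s(z)=\frac{s(1+i)}{s(1+i)-z}$$
is holomorphic near $\Sigma$ and bounded by $\sqrt2$ on $\Sigma$. Also $h_s(0)=1$, and $\sup_\Sigma|qh_s|\to0$ as $s\to0$. The complement of $\Sigma$ is connected. By Runge's theorem there is a polynomial $h$ with $h(0)=1$, such that $|h|\le2$ and $|qh|\le3^{-d}\eta$ on $\Sigma$. Take $p=q\,(1-(1-h)^d)$.
\end{proof}

\begin{definition}
A \emph{configuration} consists of a mixed block $T$ on a space $H$ with $\dim H\ge2$, vectors $u,v\in H$, a basis $\mathbf e$ and an orthonormal basis $\mathbf o$ of $H$, a finite set $\PP$ of polynomials, and a star-shaped open set $U$, subject to the following conditions:
\begin{enumerate}
\item[(C1)] $\|u\|,\|v\|<\varepsilon$, and $D=T-u\otimes v$ has simple spectrum contained in $\B_\varepsilon\setminus\sigma(T)$;
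\item[(C2)] $De_k=\lambda_ke_k$ for all $k$, $\kappa(\mathbf e)<1+\varepsilon$ and $\theta(\mathbf e,\mathbf o)<\varepsilon$;
\item[(C3)] $\B\cup\sigma(T)\subset U\subset\B_\varepsilon$;
\item[(C4)] $z/2\in\PP$, and $\|p(T)\|<2$ and $\sup_U|p|<2$ for all $p\in\PP$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{step}
Given a configuration, a number $0<\delta<1$ and a point $\omega\in\B$, there is a second configuration, denoted by primes, with $H'\supsetneq H$ and $\PP'\supset\PP$, such that:
\begin{enumerate}
\item[(a)] $T'$ is a $\delta$-extension of $T$;
\item[(b)] for some $\mu>0$ we have $\Phi_{T'}^\mu(a,b)\ge\mu/10$ for all unit vectors $a,b\in H$;
\item[(c)] every element of $\NN_1(T')$ lies within $\delta$ of $p(T')$ for some $p\in\PP'$;
\item[(d)] the numbers $\|u'-u\|$ and $\|v'-v\|$ are less than $\delta$, and so are $\|e'_k-e_k\|$, $\|o'_k-o_k\|$ and $|\lambda'_k-\lambda_k|$ for $k\le\dim H$;
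\item[(e)] $|\lambda_k'-\omega|<\delta$ for some $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: passing to a block.} The set $U\setminus\sigma(D)$ is open and connected, and it contains $\sigma(T)$. So there is a connected open set $\Omega\supset\sigma(T)$ with $\overline\Omega\subset U\setminus\sigma(D)$. Let $S_j$ on $K_j$ be given by Proposition \ref{absorb}. By Lemma \ref{poles} there are $u_j,v_j\in K_j$, within $1/j$ of $u,v$, such that
$$D_j=S_j-u_j\otimes v_j$$
is invertible and has simple spectrum.

There are operators $N_j$ with $\|S_j-T\oplus N_j\|\to0$, and then $\|D_j-D\oplus N_j\|\to0$. By Proposition \ref{absorb}(d), for large $j$ the resolvents of the $N_j$ exist and are uniformly bounded off $\Omega$.

Surround the points $\lambda_k$ by small open discs, whose closures are pairwise disjoint and lie in $\B_\varepsilon\setminus\overline\Omega$. Outside $\Omega$ and these discs, the resolvents of $D\oplus N_j$ are uniformly bounded. Hence for large $j$ the spectrum of $D_j$ lies in the union of $\Omega$ and the discs. Moreover, the Riesz projection $\Pi_{j,k}$ of $D_j$ for the $k$-th disc satisfies
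$$\|\Pi_{j,k}-\Pi_k\oplus0\|\to0,$$
where $\Pi_k$ is the Riesz projection of $D$ at $\lambda_k$. So for large $j$ it has rank one, and $e_{j,k}=\Pi_{j,k}e_k$ is an eigenvector of $D_j$. We have $\|e_{j,k}-e_k\|\to0$, and the corresponding eigenvalues tend to $\lambda_k$.

Put $\Pi^{(j)}=\sum_k\Pi_{j,k}$, $E_j=\ker\Pi^{(j)}$ and $A_j=D_j|_{E_j}$. Then $A_j$ has simple spectrum contained in $\Omega\setminus\{0\}$. Since $\|\Pi^{(j)}-P_H\|\to0$, we have $\|P_H|_{E_j}\|\to0$, and the following three statements hold.
\begin{itemize}
\item The Gram--Schmidt process applied to the vectors $(\Pi^{(j)})^*o_k$ yields an orthonormal basis $(o_{j,k})_k$ of $K_j\ominus E_j$ with $\|o_{j,k}-o_k\|\to0$.
\item Let $\Theta_j$ map the external sum $H\oplus E_j$ onto $K_j$, sending $e_k$ to $e_{j,k}$ and fixing $E_j$. Then $\|\Theta_j\|\to1$ and $\|\Theta_j^{-1}\|\to1$.
\item We have $\|(S_j-D_j)|_{E_j}\|\to0$. As $E_j$ is invariant under $D_j$ and the operators are uniformly bounded, $\|(p(S_j)-p(D_j))|_{E_j}\|\to0$ for every polynomial $p$.
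\end{itemize}
By the last statement, (C4) and Proposition \ref{absorb}(c), for large $j$
\begin{equation}\label{old}
\|p(S_j)\|<2\quad\text{and}\quad\|p(A_j)\|<2\qquad(p\in\PP).
\end{equation}

Choose $\kappa_0$ with $\kappa(\mathbf e)<\kappa_0<1+\varepsilon$. Fix $j$ so large that \eqref{old} holds, that $S_j$ is a $(\delta/2)$-extension of $T$, that $u$, $v$, $e_k$, $o_k$ and $\lambda_k$ have all moved by less than $\delta/2$, and that
\begin{equation}\label{room}
\max\{\|\Theta_j\|,\|\Theta_j^{-1}\|\}^2\kappa_0<1+\varepsilon,\qquad\sum_k\psi(\|e_{j,k}-o_{j,k}\|)<\varepsilon.
\end{equation}
Write $S,K,A,E,\mu$ for $S_j,K_j,A_j,E_j,\mu_j$.

\smallskip

\emph{Step 2: the new polynomials.} Let
$$\Sigma=\B\cup\bigcup_{\lambda\in\sigma(A)}[-1,\lambda].$$
This is a compact star-shaped subset of $U$. Take a finite $(\delta/4)$-net of $\NN_1(S)$. By Lemma \ref{peak}, each element of the net equals $p(S)$ for a polynomial $p$ which is as small as we like on $\Sigma$. Since $A$ is diagonalizable and $\sigma(A)\subset\Sigma$, we can arrange that
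\begin{equation}\label{new}
\sup_\Sigma|p|\le\delta/4,\qquad\|p(A)\|\le\delta/4.
\end{equation}
Let $\PP'$ consist of $\PP$ and these polynomials. Put $U'=\{z:\operatorname{dist}(z,\Sigma)<\rho\}$, with $\rho>0$ so small that $U'\subset U$ and $\sup_{U'}|p|<2$ for all $p\in\PP'$. The set $U'$ is star-shaped.

\smallskip

\emph{Step 3: the new basis.} Apply Lemma \ref{dilution} to $A$, obtaining $B$, $F$, $\mathbf f$ and $V$. Choose $\omega'\in\B\setminus(\sigma(D_j)\cup\{0\})$ with $|\omega'-\omega|<\delta/2$. Enlarge $B$ by a one dimensional orthogonal summand with eigenvalue $\omega'$. Append a unit vector of this summand to both bases of the lemma, and let $V$ vanish on it. We keep the same notation for the enlarged objects.

Put $H'=K\oplus F$. Let $\widehat{\mathbf e}$ consist of the vectors $e_{j,k}$ followed by $\mathbf f$. It is a basis of eigenvectors of $D_j\oplus B$. Let $\mathbf o'$ consist of the vectors $o_{j,k}$ followed by the orthonormal basis of $E\oplus F$. If the tolerance in Lemma \ref{dilution} is small enough, \eqref{room} gives
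\begin{equation}\label{hat}
\kappa(\widehat{\mathbf e})<1+\varepsilon,\qquad\theta(\widehat{\mathbf e},\mathbf o')<\varepsilon.
\end{equation}
Furthermore $\sigma(B)\subset\Sigma\setminus\{0\}$. By \eqref{old}, \eqref{new} and Lemma \ref{dilution}(a),
\begin{equation}\label{bounds}
\|p(S\oplus B)\|<2\quad(p\in\PP'),
\end{equation}
and $\|p(B)\|\le\delta/4$ for the polynomials added in Step 2.

\smallskip

\emph{Step 4: separating the eigenvalues.} The eigenvalues of $D_j\oplus B$ have to be separated along the basis $\widehat{\mathbf e}$, while $S$ must survive, up to similarity, as an exact summand.

Extend $V$ to $H'$ by $Ve_{j,k}=0$. Then $VK\subset F$, so with respect to $K\oplus F$
$$V=\begin{pmatrix}0&V_{12}\\V_{21}&V_{22}\end{pmatrix}.$$
The spectra of $S$ and $B$ are disjoint. Therefore the Sylvester equations
$$R_{12}B-SR_{12}=V_{12},\qquad R_{21}S-BR_{21}=V_{21}$$
have solutions. Let $R$ be the off-diagonal operator with these entries. For small $s>0$ choose $B_s$ with simple spectrum and $\|B_s-B-sV_{22}\|\le s^2$. Put
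$$T_s=e^{sR}(S\oplus B_s)e^{-sR}=S\oplus B+sV+O(s^2).$$
For small $s$ the operator $T_s$ is a mixed block, its spectrum lies in $U'$, and
\begin{equation}\label{conj}
\NN(T_s)=e^{sR}\big(\NN(S)\oplus0\big)e^{-sR}.
\end{equation}

By \eqref{conj} and Lemma \ref{criterion}, for small $s$ the operator $T_s$ is a $\gamma$-extension of $S$ with $\gamma\le\min\{\delta/2,\mu/40\}$. This gives (a) and (b) for $T_s$. Again by \eqref{conj}, $\NN_1(T_s)$ tends to $\NN_1(S)\oplus0$ in the Hausdorff metric. Also $p(T_s)\to p(S)\oplus p(B)$ for every polynomial $p$. So Steps 2 and 3 give (c), and \eqref{bounds} gives (C4).

Next,
$$T_s-u_j\otimes v_j=(D_j\oplus B+sV)+O(s^2).$$
The operator in brackets is diagonal in the fixed basis $\widehat{\mathbf e}$. By Lemma \ref{dilution}(c), for small $s$ its eigenvalues are at mutual distance at least $3cs$, where $c>0$ does not depend on $s$. On the circles of radius $cs$ about them its resolvent is $O(1/s)$. Hence a perturbation of order $s^2$ changes each of its rank-one Riesz projections by $O(s)$. Thus $T_s-u_j\otimes v_j$ has simple spectrum and a basis of eigenvectors tending to $\widehat{\mathbf e}$, and its eigenvalues tend to those of $D_j\oplus B$. In view of \eqref{hat}, conditions (C2), (d) and (e) hold for small $s$.

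Fix such an $s$ and put $T'=T_s$. By Lemma \ref{poles}, an arbitrarily small change of $(u_j,v_j)$ to $(u',v')$ makes the spectrum of $T'-u'\otimes v'$ disjoint from $\sigma(T')$. Simple eigenvalues and their eigenvectors vary continuously, so this change preserves (C2), (d) and (e), and gives (C1).
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We start with
$$H_0=\C^2,\quad T_0=\operatorname{diag}(0,-1),\quad \PP_0=\{z/2\},\quad U_0=\B_\varepsilon.$$
Take very small vectors $u_0,v_0$ as in Lemma \ref{poles}. Then $T_0-u_0\otimes v_0$ has a basis of eigenvectors close to the standard one, and we obtain a configuration.

Let $\{\omega_n\}$ be dense in $\B$. We pass from the $n$-th configuration to the next by Proposition \ref{step}, with the point $\omega_n$ and a tolerance $\delta_n$. Denote by $\mu_{n+1}$ the number given by part (b). Once the $n$-th configuration is known, where $n\ge1$, choose $\eta_n>0$ such that:
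\begin{enumerate}
\item[(1)] $\eta_n\le\min\{1/n,\mu_n/20\}$;
\item[(2)] $\eta_n\sum_kk4^{k-1}|a_k|\le1/n$ for each $\sum_ka_kz^k\in\PP_n$;
\item[(3)] if each vector of $\mathbf e^{(n)}$ is moved by at most $\eta_n$, in any larger Hilbert space, then every unit vector of $H_n$ lies within $1/n$ of the span of the new vectors; and the same holds for $\mathbf o^{(n)}$.
\end{enumerate}
The tolerances are chosen recursively so that $\sum_{m\ge n}\delta_m\le\eta_n$ for all $n\ge1$.

\smallskip

\emph{The limit operator.} Let $H$ be the completion of $\bigcup_nH_n$, and write $P_n=P_{H_n}$. By (C4) we have $\|T_n\|<4$. By (E1) the operators $T_nP_n$ converge strongly to an operator $T$, and
$$\|T\|\le4,\qquad\|(T-T_n)|_{H_n}\|\le\eta_n.$$
The sets $\PP_n$ increase, so $\|p(T)\|\le2$ for every $p\in\bigcup_n\PP_n$. On $H_n$ we have $T^k-T_n^k=\sum_{i<k}T^i(T-T_n)T_n^{k-1-i}$. Hence (2) yields
\begin{equation}\label{head}
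\|(p(T)-p(T_n))|_{H_n}\|\le1/n\qquad(p\in\PP_n).
\end{equation}

\smallskip

\emph{The basis.} By Proposition \ref{step}(d), the sequences $u_n$, $v_n$, $e_k^{(n)}$, $o_k^{(n)}$ and $\lambda_k^{(n)}$ converge as $n\to\infty$. Call the limits $u$, $v$, $e_k$, $o_k$ and $\lambda_k$. Then $\|u\|,\|v\|\le\varepsilon$, the operator $D=T-u\otimes v$ is bounded, and $De_k=\lambda_ke_k$.

By (3), both $\{e_k\}$ and $\{o_k\}$ have dense span. In particular $\{o_k\}$ is an orthonormal basis, and (i) follows from (C2). The three inequalities which define $\kappa$ pass to the limit, with constant $1+\varepsilon$, for finite linear combinations of the $e_k$. The third shows that $e_k\ne0$, and then the first shows that $\{e_k\}$ is a Schauder basis satisfying (ii). The second and third give (iii).

All $\lambda_k$ lie in $\overline{\B_\varepsilon}$. By Proposition \ref{step}(e), each $\omega_n$ lies within $\delta_n+\eta_{n+1}$ of some $\lambda_k$. So the closure of $\{\lambda_k\}$ contains $\B$.

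\smallskip

\emph{Absence of invariant subspaces.} Let $\xi,\zeta\in H$ be unit vectors. Choose $n\ge1$ and unit vectors $a,b\in H_{n-1}$ with
$$\|\xi-a\|^2+\|\zeta-b\|^2\le1/40.$$
For every $m\ge n$, Proposition \ref{step}(b), condition (E2) and (1) give
$$\Phi_{T_m}^{\mu_n}(a,b)\ge\frac{\mu_n}{10}-\eta_n\ge\frac{\mu_n}{20}.$$
Taking $x=P_m\xi$ and $y=P_m\zeta$ in the definition of $\Phi$, we obtain
$$r_{T_m}(P_m\xi,P_m\zeta)\ge\frac{\mu_n}{40}.$$
By Proposition \ref{step}(c) there is $p_m\in\PP_m$ with
$$|\pe{p_m(T_m)P_m\xi,P_m\zeta}|\ge\frac{\mu_n}{40}-\delta_{m-1}.$$
Using \eqref{head} and $\|p_m(T)\|\le2$, we conclude that
$$|\pe{p_m(T)\xi,\zeta}|\ge\frac{\mu_n}{40}-\delta_{m-1}-\frac1m-2\|\xi-P_m\xi\|-2\|\zeta-P_m\zeta\|.$$
The right hand side is positive for large $m$. So no non zero vector is orthogonal to the orbit of a non zero vector, and $T$ has no non trivial closed invariant subspace.

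Replacing $T$ and $D$ by $T+I$ and $D+I$ gives (iv) and affects none of the other assertions. \qed

\section{The sharpness of Theorem \ref{main}}\label{sec3}

Let us say that a Schauder basis of a separable, infinite dimensional Hilbert space has \emph{Pearcy's property} if $D+u\otimes v$ has a non trivial closed invariant subspace for every bounded operator $D$ which is diagonal with respect to it and for all vectors $u,v$.

A bounded operator which is diagonal with respect to a Riesz basis is similar to a normal operator. So Riesz bases have Pearcy's property, by \cite{GJWZ}. We combine this with two classical facts (see \cite[Chapter VI]{GK}). A Schauder basis which is quadratically close to an orthonormal basis is a Riesz basis. So is every normalized unconditional basis.

\begin{corollary}
Let $0<p<\infty$. The following are equivalent:
\begin{enumerate}
\item[(a)] every Schauder basis $\{e_k\}$ such that $\sum_k\|e_k-o_k\|^p<\infty$ for some orthonormal basis $\{o_k\}$ has Pearcy's property;
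\item[(b)] $p\le2$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $p\le2$, such a basis is a Riesz basis. Theorem \ref{main} with $\psi(t)=t^2/\log(e+1/t)$ gives a single counterexample for all $p>2$.
\end{proof}

The \emph{conditionality constants} of a basis are the numbers
$$k_m=\sup\Big\{\Big\|\sum_{k\in I}c_ke_k\Big\|:\ |I|\le m,\ \Big\|\sum_kc_ke_k\Big\|\le1\Big\}.$$
They are bounded exactly when the basis is unconditional.

\begin{corollary}
Let $1<M_1\le M_2\le\cdots$. Every Schauder basis with $k_m\le M_m$ for all $m$ has Pearcy's property if and only if $\{M_m\}$ is bounded.
\end{corollary}

\begin{proof}
If $\{M_m\}$ is bounded, such a basis becomes a Riesz basis after normalization. Otherwise choose $\varepsilon$ with $(1+\varepsilon)^2\le M_1$, and apply Theorem \ref{main} with $L_m=M_m/(1+\varepsilon)^2$. Part (iii) gives $k_m\le M_m$.
\end{proof}

We finish with the coefficient conditions from which the subject started. For a general basis, put $u=\sum_k\alpha_ke_k$ and $\beta_k=\pe{v,e_k}$. Then $D+u\otimes v$ has the matrix $(\lambda_k\delta_{kl}+\alpha_k\overline{\beta_l})$, as in the orthonormal case. For orthonormal bases, the results of \cite{FJKP}, \cite{FX}, \cite{GG1}, \cite{GG2} and \cite{GJWZ} successively filled the square $(0,2]\times(0,2]$ of exponents $(p,q)$ for which $\alpha\in\ell^p$ and $\beta\in\ell^q$ guarantee an invariant subspace. Our examples lie immediately beyond its corner.

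\begin{corollary}
There is an operator $D+u\otimes v$ without non trivial closed invariant subspaces, with $D$ bounded and diagonal with respect to a seminormalized Schauder basis of a Hilbert space, such that
$$\sum_k|\beta_k|^2<\infty\qquad\text{and}\qquad\sum_k|\alpha_k|^p<\infty\quad\text{for every }p>2.$$
The same holds with $\alpha$ and $\beta$ interchanged.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} with $L_m=1+\log m$. By (iii), the basis and its biorthogonal system are seminormalized. The upper estimate in (iii) gives $\beta\in\ell^2$. The lower one shows that the $m$-th largest of the numbers $|\alpha_k|$ is at most $(1+\varepsilon)\|u\|(1+\log m)m^{-1/2}$. For the last assertion, pass to the adjoint $D^*+v\otimes u$ and the biorthogonal basis.
\end{proof}

\end{document}
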